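\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ghat}{\widehat{\Gamma}}

\begin{document}

\title[The properness problem]{The properness problem for affine actions of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We will consider the problem of deciding whether a group of affine maps with integer coefficients acts properly discontinuously. We will show that it has no algorithmic solution, even when the group is free and its linear part is a fixed faithful representation. The examples come from infinite families of reflections whose Cartan matrix encodes a Diophantine equation. It follows that no checkable certificate, such as the crooked planes of dimension three, accounts for all Margulis spacetimes of higher dimension.
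\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The subject of this paper is the {\em properness problem}: given finitely many affine maps with integer coefficients, decide whether the group they generate acts properly discontinuously. We will prove that no algorithm does this. The failure occurs for one free group, in one dimension, with one faithful linear part, so that the input consists of translation vectors only.

Criteria for properness have been sought ever since Milnor asked whether a non-abelian free group can act properly on affine space~\cite{Mil}. Margulis found such actions in dimension three~\cite{Mar}, and their quotients are now called {\em Margulis spacetimes}. Drumm showed that a group acts properly if its generators pair disjoint halfspaces bounded by {\em crooked planes}~\cite{Dr}.

For a convex cocompact linear part, the three-dimensional picture is complete. Goldman, Labourie and Margulis proved that the proper deformations form an open convex cone, together with its opposite~\cite{GLM}. Danciger, Gu\'eritaud and Kassel proved that each of them has a fundamental domain bounded by crooked planes~\cite{DGK16}. In this setting, then, a proper action always comes with a finite piece of data which certifies it.

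Higher-dimensional examples were built by Abels, Margulis and Soifer~\cite{AMS} and by Smilga~\cite{Sm}. The criterion of~\cite{GLM} has been extended to Anosov linear parts by Ghosh and Treib~\cite{GT} and by Ghosh~\cite{Gh}; see~\cite{BCS} for a recent application and~\cite{DDGS} for a survey. These works leave the following question open: is there an {\em effective} criterion for the properness of an affine action of a free group, with no hypothesis on its linear part?

The answer is negative, in a strong sense. Given any recursively enumerable set $S$ of positive integers, we construct a faithful integral representation of a free group, and a curve of cocycles $u_e=u_0+e^2u_1+e^4u_2$, such that the action defined by $u_e$ is proper exactly when $e\notin S$. Thus the proper actions cannot even be listed by an algorithm. We know of no earlier result of this kind for free groups. Mihailova's construction~\cite{Mih}, the usual source of undecidability for matrix groups, produces subgroups which are far from free. Kapovich's theorem on discreteness~\cite{Kap} concerns machines computing with real numbers, whereas our groups are integral, hence discrete.

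Our starting point is an idea of Danciger, Gu\'eritaud and Kassel~\cite{DGK20}. They obtain proper affine actions by differentiating the Cartan matrix of a finitely generated reflection group. We use {\em infinitely} many reflections, permuted by a free group. The Cartan matrix is then a function on that group, and there is room in it for a Diophantine equation. Each solution produces two reflections with a common fixed point. When there is no solution, a positivity property of the Cartan matrix forces properness. Matrix coefficients have been used before to encode Diophantine equations, for instance in~\cite{BHHKP}.

Section~\ref{sec:affine} recalls how an infinitesimal deformation gives an affine action, and proves a test for properness. Section~\ref{sec:reflection} treats reflection systems and establishes the positivity property. In Section~\ref{sec:family} we build the family $u_e$ and prove the main result, Theorem~\ref{thm:main}. Section~\ref{sec:criteria} draws the consequences for properness criteria. Finally, Section~\ref{sec:group} transfers the construction to a reductive homogeneous space.

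\section{Affine deformations}\label{sec:affine}

An action of a group $\Gamma$ is {\em proper} if, for every compact set $K$, only finitely many $g\in\Gamma$ satisfy $gK\cap K\neq\emptyset$. An affine action on $\R^N$ has the form $g\cdot x=L(g)x+u(g)$. The representation $L$ is its {\em linear part}, and $u$ is a {\em cocycle}:
\begin{equation*}
u(gg')=u(g)+L(g)u(g').
\end{equation*}

\subsection{Dual numbers}

Let $\D=\R[\eps]/(\eps^2)$. Any scalar, vector or matrix $a$ over $\D$ will be written
\begin{equation*}
a=\bar a+\eps\dot a,
\end{equation*}
with $\bar a$ and $\dot a$ real. We call $\bar a$ the {\em standard part} of $a$.

A representation $\sigma:\Gamma\to\GL_d(\D)$ determines an affine action of $\Gamma$ on the space $M_d(\R)$ of real $d\times d$ matrices, by the rule
\begin{equation}\label{eq:action}
1+\eps\,(g\cdot X)=\sigma(g)\,(1+\eps X)\,\bar\sigma(g)^{-1}.
\end{equation}
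Its linear part is $\Ad\bar\sigma$ and its cocycle is $u(g)=\dot\sigma(g)\bar\sigma(g)^{-1}$. Observe that $g\cdot X=Y$ if and only if
\begin{equation}\label{eq:return}
\dot\sigma(g)=Y\bar\sigma(g)-\bar\sigma(g)X.
\end{equation}

\subsection{Coefficients}

We borrow the following terms from the theory of rational series~\cite{BR}.

\begin{defn}
A {\em realization} of a function $\Phi:\Gamma\to\D$ consists of a representation $\sigma:\Gamma\to\GL_d(\D)$, a vector $v$ and a covector $\varphi$, such that
\begin{equation*}
\Phi(g)=\varphi\,\sigma(g)\,v.
\end{equation*}
It is {\em minimal} if the vectors $\bar\sigma(g)\bar v$ span $\R^d$ and the covectors $\bar\varphi\,\bar\sigma(g)$ span the dual space.
\end{defn}

A minimal realization lets us read properness from a single function.

\begin{lemma}\label{lem:test}
Let $(\sigma,v,\varphi)$ be a minimal realization of $\Phi$, such that $\bar\sigma$ is injective and takes values in $\GL_d(\Z)$. Suppose that, for some $\kappa>0$,
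\begin{equation*}
|\dot\Phi(g)|\geq\kappa\,|\bar\Phi(g)|\log|\bar\Phi(g)|\qquad\text{whenever }|\bar\Phi(g)|>2.
\end{equation*}
Then the action~\eqref{eq:action} is proper.
\end{lemma}

\begin{proof}
By minimality, there is a finite set $A\subset\Gamma$ for which
\begin{equation}\label{eq:norm}
\|M\|=\max_{a,a'\in A}\left|\bar\varphi\,\bar\sigma(a)\,M\,\bar\sigma(a')\,\bar v\right|
\end{equation}
is a norm on $M_d(\R)$. Thus $\|\bar\sigma(g)\|$ is the largest of the numbers $|\bar\Phi(aga')|$. By the Leibniz rule, there is a constant $c$ such that
\begin{equation*}
|\dot\Phi(aga')|\leq c\left(\|\dot\sigma(g)\|+\|\bar\sigma(g)\|\right)
\end{equation*}
for all $g\in\Gamma$ and $a,a'\in A$.

Let $K$ be compact and suppose that $gK$ meets $K$. By~\eqref{eq:return}, $\|\dot\sigma(g)\|\leq c_K\|\bar\sigma(g)\|$, where $c_K$ depends only on $K$. Apply the hypothesis to an element $aga'$ which attains the maximum. We find that either $\|\bar\sigma(g)\|\leq2$, or
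\begin{equation*}
\kappa\log\|\bar\sigma(g)\|\leq c\,(c_K+1).
\end{equation*}
Only finitely many integer matrices satisfy these bounds, and $\bar\sigma$ is injective.
\end{proof}

\section{Reflection systems}\label{sec:reflection}

We will work with reflections given by a Cartan matrix, as in the theory of Tits and Vinberg~\cite{Vin}. The index set may be infinite, and the vectors need not be independent.

\begin{defn}
A {\em reflection system} is a family of vectors $v_p\in\D^d$ and covectors $\varphi_p$, indexed by a set $I$, such that $\varphi_p(v_p)=2$ and such that the quantities
\begin{equation*}
f_{pq}=-\varphi_p(v_q)
\end{equation*}
satisfy $\bar f_{pq}\geq100$ for $p\neq q$. Its {\em reflections} are the involutions $r_p=1-v_p\varphi_p$.

The system is {\em $\kappa$-expanding}, where $\kappa>0$, if
\begin{equation*}
\dot f_{pq}\geq\kappa\,\bar f_{pq}\log\bar f_{pq}\qquad\text{for all }p\neq q.
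\end{equation*}
\end{defn}

\subsection{Paths and their weights}

\begin{defn}
A {\em path} is a sequence $p_0,\ldots,p_m$ in $I$, with $m\geq1$, whose consecutive terms are distinct. Its {\em weight} is
\begin{equation*}
x=-\varphi_{p_0}\left(r_{p_1}\cdots r_{p_{m-1}}v_{p_m}\right).
\end{equation*}
\end{defn}

Fix a path. For $i<j$ with $p_i\neq p_j$, write $f_{ij}=f_{p_ip_j}$ and $s_{ij}=f_{ij}-2$. Expanding the product of reflections gives terms of both signs, because a path may visit an index several times. The signs disappear in the variables $s_{ij}$.

\begin{lemma}\label{lem:positive}
The weight $x$ is a polynomial in the $s_{ij}$. This polynomial depends only on the path, and its coefficients are non-negative integers. Moreover:
\begin{enumerate}
\item $\bar x\geq99^m$;
\item the terms whose monomial $M$ satisfies $\bar M\geq\bar x^{1/2}$ contribute at least $\bar x/2$ to $\bar x$.
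\end{enumerate}
\end{lemma}

\begin{proof}
Set $w_m=v_{p_m}$ and, for $i<m$,
\begin{equation*}
y_i=-\varphi_{p_i}(w_{i+1}),\qquad w_i=r_{p_i}w_{i+1}=w_{i+1}+y_iv_{p_i}.
\end{equation*}
Then $x=y_0$. Put $y_m=2$, so that $\varphi_{p_l}(w_l)=y_l$ for every $l\leq m$.

We have $y_{m-1}=f_{m-1,m}$. Let $i\leq m-2$. If the index $p_i$ occurs again in the path, let $l\geq i+2$ be the position of its next occurrence. Since $w_{i+1}=w_l+\sum_{i<j<l}y_jv_{p_j}$, we get
\begin{equation}\label{eq:rec1}
y_i=\sum_{i<j<l}f_{ij}\,y_j-y_l.
\end{equation}
If $p_i$ does not occur again, we get instead
\begin{equation}\label{eq:rec2}
y_i=\sum_{i<j<m}f_{ij}\,y_j+f_{im}.
\end{equation}
These formulas express each $y_i$ as a polynomial in the $s_{ij}$, which we now treat as independent variables.

Let $\delta_i=y_i-y_{i+1}$. Then $\delta_{m-1}=s_{m-1,m}$. Equations~\eqref{eq:rec1} and~\eqref{eq:rec2} become, respectively,
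\begin{align*}
\delta_i&=s_{i,i+1}\,y_{i+1}+\sum_{i+1<j<l}f_{ij}\,y_j+(\delta_{i+1}+\cdots+\delta_{l-1}),\\
\delta_i&=s_{i,i+1}\,y_{i+1}+y_{i+1}+\sum_{i+1<j<m}f_{ij}\,y_j+f_{im}.
\end{align*}
By descending induction, all the $\delta_i$ and $y_i$ have non-negative integer coefficients. The same formulas give $\bar\delta_i\geq98\,\bar y_{i+1}$, that is $\bar y_i\geq99\,\bar y_{i+1}$, for $i\leq m-2$. As $\bar y_{m-1}\geq100$, this proves~(1).

To bound the sum of the coefficients of $x$, set every $s_{ij}$ equal to $1$, so that every $f_{ij}$ equals $3$. The recursion gives
\begin{equation*}
y_i\leq3\,(y_{i+1}+\cdots+y_{m-1}+1)\qquad\text{for }i<m,
\end{equation*}
and therefore $y_0\leq4^m$.

Return to the actual values of the $s_{ij}$. The terms with $\bar M<\bar x^{1/2}$ contribute at most $4^m\bar x^{1/2}$. By~(1), $\bar x^{1/2}\geq9^m\geq2\cdot4^m$. Hence this contribution is at most $\bar x/2$, which proves~(2).
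\end{proof}

\begin{cor}\label{cor:expand}
In a $\kappa$-expanding system, the weight of every path satisfies
\begin{equation*}
\dot x\geq\frac{\kappa}{4}\,\bar x\log\bar x.
\end{equation*}
\end{cor}

\begin{proof}
We have $\dot s_{ij}=\dot f_{ij}\geq\kappa\,\bar s_{ij}\log\bar s_{ij}$. By the Leibniz rule, every monomial satisfies $\dot M\geq\kappa\,\bar M\log\bar M\geq0$. Keep only the terms in Lemma~\ref{lem:positive}(2), for which $\log\bar M\geq\frac12\log\bar x$.
\end{proof}

\subsection{Common fixed points}

At the other extreme, a pair of reflections may not be deformed at all.

\begin{lemma}\label{lem:fixed}
Suppose that $p\neq q$ and $\dot f_{pq}=\dot f_{qp}=0$. Then $r_p$ and $r_q$ have a common fixed point in the action~\eqref{eq:action}.
\end{lemma}

\begin{proof}
The matrix $(\varphi_a(v_{a'}))_{a,a'\in\{p,q\}}$ is real, and its determinant $4-\bar f_{pq}\bar f_{qp}$ is non-zero. Consequently
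\begin{align*}
\D^d&=\D v_p\oplus\D v_q\oplus H, & H&=\ker\varphi_p\cap\ker\varphi_q,\\
\R^d&=\R\bar v_p\oplus\R\bar v_q\oplus\bar H, & \bar H&=\ker\bar\varphi_p\cap\ker\bar\varphi_q.
\end{align*}
Every vector of $\bar H$ is the standard part of a vector of $H$, namely its projection to $H$. Let $U$ be the $\D$-linear map which sends $\bar v_p$ to $v_p$, $\bar v_q$ to $v_q$, and a basis of $\bar H$ to such lifts. Then $U=1+\eps X$ for some real matrix $X$.

For $a\in\{p,q\}$, we check on this basis that $\varphi_aU=\bar\varphi_a$. Therefore
\begin{equation*}
r_aU=U-v_a\bar\varphi_a=U\bar r_a,
\end{equation*}
which says that $r_a$ fixes $X$.
\end{proof}

\subsection{A basic example}\label{sec:basic}

Take $I=\{1,2,3\}$, let $v_1,v_2,v_3$ be the standard basis of $\D^3$, and define the covectors by
\begin{equation*}
f_{pq}=100+\eps\qquad(p\neq q).
\end{equation*}
This system is $\kappa$-expanding for $\kappa=1/(100\log100)$. The reflections $\bar r_p$ are integer matrices. They preserve the symmetric form with matrix $(\bar\varphi_p(\bar v_q))$, which has signature $(2,1)$.

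Fix $k\geq2$. In the free product of three groups of order two, with generators again denoted $r_1,r_2,r_3$, set
\begin{equation*}
t_j=(r_1r_2)^j\,r_3\,(r_1r_2)^{-j},\qquad a_j=t_{2j-1}t_{2j}.
\end{equation*}
A non-empty reduced word of length $\ell$ in $a_1,\ldots,a_k$ is a product of $2\ell$ factors $t_j$, with consecutive indices distinct. Its reduced expression in the $r_p$ contains $r_3$ exactly $2\ell$ times, and begins and ends with $r_1$. In particular, $a_1,\ldots,a_k$ is a basis of a free group $\Lambda$. We write $|\gamma|$ for word length in this basis, and $\tau:\Lambda\to\GL_3(\D)$ for the representation given by the reflections. Set
\begin{equation*}
b(\gamma)=-\varphi_3\,\tau(\gamma)\,v_3.
\end{equation*}

\begin{lemma}\label{lem:basic}
The function $\bar b$ is integer-valued and $b(1)=-2$. There is $\kappa_0>0$ such that, for all $\gamma\neq1$,
\begin{equation*}
\bar b(\gamma)\geq99^{|\gamma|},\qquad\dot b(\gamma)\geq\kappa_0\,\bar b(\gamma)\log\bar b(\gamma).
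\end{equation*}
Furthermore, the matrices $\bar\tau(\gamma)$, for $\gamma\in[\Lambda,\Lambda]$, span $M_3(\R)$.
\end{lemma}

\begin{proof}
The first two assertions are clear. For $\gamma\neq1$, the number $b(\gamma)$ is the weight of the path which starts at $3$, runs through the letters of $\gamma$, and ends at $3$. So the inequalities follow from Lemma~\ref{lem:positive} and Corollary~\ref{cor:expand}. In particular, $\bar\tau$ is injective.

A subgroup of $\operatorname{O}(2,1)$ which preserves a line or a plane of $\C^3$ is virtually solvable. The non-abelian free group $\bar\tau([\Lambda,\Lambda])$ is therefore irreducible on $\C^3$, and the last assertion is Burnside's theorem.
\end{proof}

\section{How to get an undecidable family}\label{sec:family}

We will write a Diophantine equation into a function on $\Lambda$, and then use this function as the Cartan matrix of a second reflection system. We need the theorem of Davis, Matiyasevich, Putnam and Robinson.

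\begin{thm}\cite{Mat,Dav}\label{thm:mrdp}
For every recursively enumerable set $S$ of positive integers, there exist $k\geq2$ and $P\in\Z[n_1,\ldots,n_k]$ such that
\begin{equation*}
S=\{n_1~\mid~n\in\Z^k,\ P(n)=0\}.
\end{equation*}
\end{thm}

(The theorem is usually stated for unknowns in the positive integers. Lagrange's four-square theorem converts it to this form.)

Fix $S$, $k$ and $P$, and let $\Lambda$ be the free group of rank $k$ from~\S\ref{sec:basic}. For $\gamma\in\Lambda$, denote by $n=n(\gamma)\in\Z^k$ its image in the abelianization. Set
\begin{equation*}
Q(n)=51\,P(n)^2P(-n)^2,\qquad C=2Q(0)-2.
\end{equation*}
If $Q(n)=0$, then $|n_1|\in S$. In particular $Q(0)\geq51$ and $C\geq100$.

\subsection{Step one: choose a function on the free group}\label{sec:stepone}

For a real number $e>0$, set
\begin{equation*}
B_e(t)=t^2(t^2-e^2)^2
\end{equation*}
and define $f_e:\Lambda\to\D$ by
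\begin{equation}\label{eq:f}
f_e(\gamma)=C+n_1^4+Q(n)\,b(\gamma)+\eps B_e(n_1).
\end{equation}
Then $f_e(1)=-2$, while $\bar f_e(\gamma)\geq100$ for $\gamma\neq1$. The standard part does not depend on $e$, and we denote it by $\bar f$.

\begin{lemma}\label{lem:dichotomy}
If $e\in S$, there exists $\gamma\neq1$ such that $\dot f_e(\gamma)=\dot f_e(\gamma^{-1})=0$. If $e\notin S$, there exists $\kappa>0$ such that
\begin{equation*}
\dot f_e(\gamma)\geq\kappa\,\bar f(\gamma)\log\bar f(\gamma)\qquad\text{for all }\gamma\neq1.
\end{equation*}
\end{lemma}

\begin{proof}
We have $\dot f_e(\gamma)=Q(n)\,\dot b(\gamma)+B_e(n_1)$. If $e\in S$, choose $\gamma$ so that $P(n)=0$ and $n_1=e$. Then $\gamma\neq1$, and both terms vanish at $\gamma$ and at $\gamma^{-1}$.

Now let $e\notin S$ and $\gamma\neq1$. Suppose first that $Q(n)\neq0$, so that $Q(n)\geq1$. Since $|n_i|\leq|\gamma|$ and $\bar b(\gamma)\geq99^{|\gamma|}$, both $C+n_1^4$ and $Q(n)$ are bounded by a constant multiple of $\bar b(\gamma)$. Hence there are constants $K,K'$ with
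\begin{equation}\label{eq:compare}
\bar f(\gamma)\leq K\,Q(n)\,\bar b(\gamma),\qquad\log\bar f(\gamma)\leq K'\log\bar b(\gamma).
\end{equation}
By Lemma~\ref{lem:basic},
\begin{equation*}
\dot f_e(\gamma)\geq\kappa_0\,Q(n)\,\bar b(\gamma)\log\bar b(\gamma)\geq\frac{\kappa_0}{KK'}\,\bar f(\gamma)\log\bar f(\gamma).
\end{equation*}

Suppose next that $Q(n)=0$. Then $|n_1|\in S$, so the integer $n_1$ is different from $0$ and $\pm e$. In this case
\begin{equation*}
\frac{\dot f_e(\gamma)}{\bar f(\gamma)\log\bar f(\gamma)}=\frac{n_1^2(n_1^2-e^2)^2}{(C+n_1^4)\log(C+n_1^4)}.
\end{equation*}
The right-hand side is positive and tends to infinity with $|n_1|$. It is therefore bounded below by a positive constant.
\end{proof}

\begin{lemma}\label{lem:realize}
The function $-f_e$ has a minimal realization $(\sigma_e,v_e,\varphi_e)$ on $\Lambda$ with the following properties:
\begin{itemize}
\item the standard parts $\bar\sigma,\bar v,\bar\varphi$ have integer entries and do not depend on~$e$;
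\item the entries of $\dot\sigma_e(\gamma),\dot v_e,\dot\varphi_e$ are rational linear combinations of $1$, $e^2$ and $e^4$, with coefficients independent of $e$.
\end{itemize}
\end{lemma}

\begin{proof}
The realization will be a direct sum of two pieces.

The first piece accounts for $y(t)=C+t^4+\eps B_e(t)$. Let $\Delta$ be the forward difference operator. The polynomials $\Delta^i\bar y$, for $0\leq i\leq4$, form a basis of the polynomials of degree at most $4$. Since $\Delta^5B_e$ has degree $1$, we may write $\Delta^5B_e=\sum_{i=0}^4\beta_i\Delta^i\bar y$. Then
\begin{equation*}
\Delta^5y=\eps\sum_{i=0}^4\beta_i\,\Delta^iy.
\end{equation*}
Thus the column vector $Y=(y,\Delta y,\ldots,\Delta^4y)$ satisfies
\begin{equation*}
Y(t+1)=T\,Y(t),\qquad T=1+J+\eps J'.
\end{equation*}
Here $J$ is the nilpotent upper Jordan block, and the only non-zero row of $J'$ is the last one, equal to $(\beta_0,\ldots,\beta_4)$. Let $\gamma$ act on $\D^5$ by $T^{n_1}$. Together with the vector $Y(0)$ and minus the first coordinate function, this realizes $-y(n_1)$. The last coordinate of $\bar Y(0)$ is $24$, so this realization is minimal. Both $J'$ and $\dot Y(0)$ depend linearly on $B_e$.

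For the second piece, let $W$ be the real span of the integer translates of the polynomial $Q$. It is finite-dimensional, and we choose a basis of the lattice spanned by these translates. The group $\Lambda$ acts on $W$ by translating the variable by $n(\gamma)$. With the vector $Q$ and the covector given by evaluation at $0$, this is a minimal realization of $Q(n)$, with integer entries. Its tensor product with $(\tau,v_3,\varphi_3)$ realizes $-Q(n)\,b(\gamma)$.

The direct sum realizes $-f_e$ and has the two listed properties. It remains to check that it is minimal. Let $\mathcal A$ be the algebra spanned by $\bar\sigma(\Lambda)$, acting on
\begin{equation*}
\R^5\oplus(W\otimes\R^3).
\end{equation*}
For $\gamma\in[\Lambda,\Lambda]$, we have $\bar\sigma(\gamma)-1=0\oplus\bigl(1\otimes(\bar\tau(\gamma)-1)\bigr)$. By Lemma~\ref{lem:basic}, the matrices $\bar\tau(\gamma)-1$ span a non-zero two-sided ideal of $M_3(\R)$, hence all of it. So $\mathcal A$ contains $0\oplus(1\otimes M_3(\R))$. It follows that
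\begin{equation*}
\mathcal A=\mathcal A_1\oplus\bigl(\mathcal A_W\otimes M_3(\R)\bigr),
\end{equation*}
where $\mathcal A_1$ and $\mathcal A_W$ are the algebras spanned by $\Lambda$ on $\R^5$ and on $W$. Minimality of the sum now follows from minimality on $\R^5$ and on $W$.
\end{proof}

\subsection{Step two: add a reflection}\label{sec:steptwo}

Let $d=5+3\dim W$, and let
\begin{equation*}
\Ghat=\Lambda*\langle r\mid r^2\rangle.
\end{equation*}
As $\varphi_e(v_e)=-f_e(1)=2$, we may extend $\sigma_e$ to $\Ghat$ by setting
\begin{equation*}
\sigma_e(r)=1-v_e\varphi_e.
\end{equation*}
The standard part $\bar\sigma$ still takes values in $\GL_d(\Z)$ and is independent of $e$. Define
\begin{equation*}
\Phi_e(g)=\varphi_e\,\sigma_e(g)\,v_e,\qquad g\in\Ghat.
\end{equation*}

From now on, the index set is $I=\Lambda$. For $p\in\Lambda$, set $v_p=\sigma_e(p)v_e$ and $\varphi_p=\varphi_e\sigma_e(p)^{-1}$. This is a reflection system, with
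\begin{equation*}
f_{pq}=f_e(p^{-1}q),\qquad r_p=\sigma_e(prp^{-1}).
\end{equation*}

\begin{lemma}\label{lem:words}
For each $g\in\Ghat$, either $\Phi_e(g)=\pm2$, or $\Phi_e(g)$ is, up to sign, the weight of a path which depends only on $g$. Moreover, $\bar\sigma$ and $\Ad\bar\sigma$ are injective.
\end{lemma}

\begin{proof}
Since $\varphi_e\sigma_e(r)=-\varphi_e$ and $\sigma_e(r)v_e=-v_e$, deleting a letter $r$ at either end of $g$ only changes the sign of $\Phi_e(g)$. After doing so, either $g=1$, or
\begin{equation}\label{eq:word}
g=\gamma_0\,r\,\gamma_1\,r\cdots r\,\gamma_j,\qquad j\geq0,\quad\gamma_i\in\Lambda\setminus\{1\}.
\end{equation}
In the second case, put $p_0=1$ and $p_{i+1}=\gamma_0\cdots\gamma_i$. Then $p_0,\ldots,p_{j+1}$ is a path, and
\begin{equation*}
\sigma_e(g)=r_{p_1}\cdots r_{p_j}\,\sigma_e(p_{j+1}).
\end{equation*}
So $-\Phi_e(g)$ is the weight of this path.

Every non-trivial element of $\Ghat$ is conjugate to an element $g$ of the form~\eqref{eq:word}. For such an element, $|\bar\Phi_e(g)|\geq99$ by Lemma~\ref{lem:positive}, so $\bar\sigma(g)\neq1$. Thus $\bar\sigma$ is injective. So is $\Ad\bar\sigma$, because the center of $\Ghat$ is trivial.
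\end{proof}

\begin{thm}\label{thm:main}
Let $S$ be a recursively enumerable set of positive integers. There exist a finitely generated free group $\Gamma$, a faithful representation $L:\Gamma\to\SL_N(\Z)$, and cocycles $u_0,u_1,u_2:\Gamma\to\Z^N$ with the following property. For each real number $e>0$, the affine action of $\Gamma$ on $\R^N$ with linear part $L$ and cocycle
\begin{equation*}
u_e=u_0+e^2u_1+e^4u_2
\end{equation*}
is proper if $e\notin S$. If $e\in S$, some non-trivial element of $\Gamma$ fixes a point, and the action is not proper.
\end{thm}

(The subscript in $u_e$ always stands for the parameter, and $u_0,u_1,u_2$ for the three coefficients.)

\begin{proof}
Let $\Gamma=\Lambda*r\Lambda r$, a free group of rank $2k$ and of index two in $\Ghat$. Let $N=d^2$ and $L=\Ad\bar\sigma$. By Lemma~\ref{lem:words}, $L$ is faithful. It takes values in $\SL_N(\Z)$, since conjugation has determinant one.

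Consider the action~\eqref{eq:action} defined by $\sigma_e$. By Lemma~\ref{lem:realize} and the Leibniz rule, its cocycle is a combination of $1$, $e^2$ and $e^4$ with rational coefficients. Each coefficient is itself a cocycle, because the cocycle identity is linear and holds for every $e$. Multiply all three by a common denominator of their values on a basis of $\Gamma$. They become integral, and the action is merely conjugated by a dilation.

Suppose that $e\notin S$. By Lemma~\ref{lem:dichotomy}, the reflection system is $\kappa$-expanding for some $\kappa>0$. Lemma~\ref{lem:words} and Corollary~\ref{cor:expand} then give
\begin{equation*}
|\dot\Phi_e(g)|\geq\frac{\kappa}{4}\,|\bar\Phi_e(g)|\log|\bar\Phi_e(g)|\qquad\text{whenever }|\bar\Phi_e(g)|>2.
\end{equation*}
The realization of $\Phi_e$ is minimal, since its restriction to $\Lambda$ already is. By Lemma~\ref{lem:test}, $\Ghat$ acts properly, and therefore so does $\Gamma$.

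Suppose that $e\in S$, and let $\gamma$ be given by Lemma~\ref{lem:dichotomy}. By Lemma~\ref{lem:fixed}, the elements $r$ and $\gamma r\gamma^{-1}$ have a common fixed point. Their product $(r\gamma r)\gamma^{-1}$ is an element of infinite order of $\Gamma$.
\end{proof}

\begin{rem}
The linear part preserves the bilinear form $\operatorname{tr}(XY)$. For $e\notin S$, the quotient is thus a complete flat pseudo-Riemannian manifold with free fundamental group.
\end{rem}

\section{Criteria for properness}\label{sec:criteria}

We now take for $S$ a set which is recursively enumerable but not recursive, such as the halting set. Its complement is not recursively enumerable. A cocycle is given to an algorithm by its values on a basis of $\Gamma$.

\begin{cor}\label{cor:undecidable}
There is a finitely generated free group $\Gamma$ such that, for every sufficiently large $N$, some faithful representation $L:\Gamma\to\SL_N(\Z)$ has the following property. The set of cocycles $u:\Gamma\to\Z^N$ which define proper actions is not recursively enumerable. In particular, the properness problem is undecidable.
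\end{cor}

\begin{proof}
In the dimension provided by Theorem~\ref{thm:main}, an enumeration of these cocycles would enumerate the positive integers outside $S$. For larger $N$, take the product with a trivial action.
\end{proof}

The same proof shows that one cannot decide whether the action is free.

\begin{defn}
A {\em certificate system} is an algorithm which receives an integral affine action and a finite string, and which accepts only if the action is proper. It {\em certifies} the actions which it accepts together with some string.
\end{defn}

Drumm's theorem gives such a system in dimension three, the string being a description of a family of disjoint crooked halfspaces paired by generators.

\begin{cor}
Every certificate system fails to certify infinitely many of the proper actions $(L,u_e)$, where $e$ is a positive integer. If ZFC is consistent, then infinitely many of these actions are proper but cannot be proved so in ZFC.
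\end{cor}

\begin{proof}
The integers $e$ whose action is certified form a recursively enumerable subset of the complement of $S$. If only finitely many were missing, that complement would be recursively enumerable.

For $e\in S$, the construction in Lemma~\ref{lem:fixed} can be carried out over the rationals. So the failure of properness is witnessed by a finite computation, which ZFC verifies. If ZFC is consistent, it therefore proves properness only for $e\notin S$, and the same argument applies.
\end{proof}

\begin{rem}
The representation $L$ is not Anosov. Indeed, choose $n$ with $P(n)=0$. Infinitely many $\gamma\in\Lambda$ have abelianization $n$, and for all of them $\bar f(\gamma^{\pm1})=C+n_1^4$. The elements $r\gamma r\gamma^{-1}$ then have unbounded cyclically reduced length, but their images all have the same eigenvalues.

We do not know whether properness is decidable for Anosov linear parts, or in dimension three. The dimension $N$ in Corollary~\ref{cor:undecidable} depends on the polynomial $P$ and is very large.
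\end{rem}

\section{Group manifolds}\label{sec:group}

We close with a curved version of the construction. For reductive homogeneous spaces, Benoist~\cite{Ben} and Kobayashi~\cite{Kob} characterize properness by the Cartan projection. Their criterion cannot be made effective either, even for free groups of integer matrices. We use the space $\GL_D(\R)$, on which $\GL_D(\R)\times\GL_D(\R)$ acts by left and right multiplication.

\begin{thm}
Let $S$ and $\Gamma$ be as in Theorem~\ref{thm:main}. There exist $D$, a faithful representation $\rho:\Gamma\to\GL_D(\Z)$, and a computable sequence of faithful representations $\rho_e:\Gamma\to\GL_D(\Z)$, $e=1,2,\ldots$, such that the action
\begin{equation*}
g\cdot X=\rho_e(g)\,X\,\rho(g)^{-1}
\end{equation*}
on $\GL_D(\R)$ is proper if and only if $e\notin S$.
\end{thm}

\begin{proof}
Consider two real reflection systems with the same index set, satisfying $f'_{pq}\geq f_{pq}^{1+\kappa}$ for all $p\neq q$. Then $f'_{pq}-2\geq(f_{pq}-2)^{1+\kappa}$. By Lemma~\ref{lem:positive}, the two weights of any path satisfy
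\begin{equation}\label{eq:dominate}
x'>x,\qquad x'\geq\tfrac12\,x^{1+\kappa/2}.
\end{equation}

Define $b'$ as in~\S\ref{sec:basic}, with $200$ in place of $100+\eps$. For $\gamma\neq1$, the pair $\bar b(\gamma)$, $b'(\gamma)$ satisfies~\eqref{eq:dominate} for some fixed $\kappa>0$. Set
\begin{equation*}
f'_e(\gamma)=C+n_1^4+B_e(n_1)+Q(n)\,b'(\gamma).
\end{equation*}
Realize $-f'_e$ by integer matrices as in Lemma~\ref{lem:realize}, using a Jordan block of size $7$ for the polynomial in $n_1$. The dimension is $D=d+2$. Adding a reflection as in~\S\ref{sec:steptwo} gives a representation $\rho_e$ of $\Ghat$, with coefficient $\Phi'_e$. It is faithful, by the proof of Lemma~\ref{lem:words}. Let $\rho$ be the sum of $\bar\sigma$ and two trivial representations.

Suppose that $e\notin S$. Then $f'_e(\gamma)>\bar f(\gamma)$ for every $\gamma\neq1$. We claim that $\log f'_e/\log\bar f$ is bounded away from $1$ on these elements. Where $Q(n)=0$, the ratio depends only on $n_1$ and tends to $3/2$ as $|n_1|\to\infty$. Where $Q(n)\neq0$, the inequalities~\eqref{eq:compare} and~\eqref{eq:dominate} give
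\begin{equation*}
f'_e(\gamma)\geq\frac{1}{2K}\,\bar f(\gamma)^{1+\kappa/(2K')},
\end{equation*}
and only finitely many such $\gamma$ have $\bar f(\gamma)$ below a given bound. This proves the claim.

So~\eqref{eq:dominate} applies, for some $\kappa'>0$, to the two systems indexed by $\Lambda$. By Lemma~\ref{lem:words},
\begin{equation*}
|\Phi'_e(g)|\geq\tfrac12\,|\bar\Phi_e(g)|^{1+\kappa'/2}\qquad\text{whenever }|\bar\Phi_e(g)|>2.
\end{equation*}
Apply this to an element $aga'$ which attains the maximum in~\eqref{eq:norm} for $M=\bar\sigma(g)$. We conclude that, in any matrix norm, $\|\rho_e(g)\|/\|\rho(g)\|$ tends to infinity as $g$ leaves the finite subsets of $\Gamma$. On the other hand, if $g\cdot X=Y$ with $X,Y$ in a compact set, then $\rho_e(g)=Y\rho(g)X^{-1}$, and this ratio is bounded. The action is therefore proper.

Suppose that $e\in S$, and choose $\gamma$ as in the proof of Lemma~\ref{lem:dichotomy}. Then $f'_e(\gamma^{\pm1})=\bar f(\gamma^{\pm1})$. The reflections $r$ and $\gamma r\gamma^{-1}$ thus have the same invertible $2\times2$ Cartan matrix in $\rho$ and in $\rho_e$. Splitting $\R^D$ as in Lemma~\ref{lem:fixed}, we obtain $X\in\GL_D(\R)$ which conjugates one pair to the other. This point is fixed by $r\gamma r\gamma^{-1}$, which has infinite order in $\Gamma$.
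\end{proof}

\end{document}
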